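# Stable Manifolds of Renormalization in Low Smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We treat two questions on the renormalization of smooth unimodal maps of bounded type. (i) We prove that the infinitely renormalizable maps $\phi(x^2)$ of a given type, with $\phi$ of class $C^2$, form an embedded $C^{1+\beta}$ hypersurface, and that the holonomy along these hypersurfaces is $C^{1+\beta}$. (ii) We prove that the hyperbolic picture of renormalization holds in the space of $C^r$ unimodal maps for every $r>2$, which is the optimal range. Both results come from an inequality on the renormalization horseshoe: the unstable expansion grows exponentially faster than the period.

**Contents.** 1. Introduction. 2. The stable lamination. 3. Expansion and period.

## 1. Introduction

Our subject is the set of all unimodal maps that are infinitely renormalizable with a given bounded type. The renormalization conjecture of Feigenbaum, Coullet–Tresser and Lanford describes this set as a stable manifold of a hyperbolic horseshoe. We ask how much smoothness this description needs.

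Let $I=[-1,1]$ and $r\ge2$. As in [4], $\mathbb A^r$ is the space of even $C^r$ functions on $I$ that vanish at $0$. The space $\mathbb B^r$ consists of the functions $\varphi(x^2)$ with $\varphi\in C^r[0,1]$ and $\varphi(0)=0$, and carries the $C^r$ norm of $\varphi$. We denote by $\mathbb U^r\subset1+\mathbb A^r$ and $\mathbb V^r\subset1+\mathbb B^r$ the open sets of maps $f:I\to(-1,1]$ whose only critical point is $0$, with $f''(0)<0$.

A map $f$ is *renormalizable* if there is $p>1$ such that, for $\lambda=f^p(0)$ and $J=[-|\lambda|,|\lambda|]$, the intervals $J,\dots,f^{p-1}(J)$ are nondegenerate and disjoint and $f^p(J)\subset J$. For the least such $p$, we put $Rf(x)=f^p(\lambda x)/\lambda$. The order of these intervals defines a permutation. The *type* of an infinitely renormalizable map is the sequence of permutations of $f,Rf,R^2f,\dots$. We fix a finite set $\Theta$ of such permutations.

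**Theorem 1.** *There is $\beta>0$ with the following property. Let $r\ge2$ and, for $\theta\in\Theta^{\mathbb N}$, let $W_\theta\subset\mathbb V^r$ be the set of all maps of type $\theta$.*

*(i) Each $W_\theta$ is an embedded $C^{1+\beta}$ submanifold of codimension one. The tangent hyperplane varies continuously on $\bigcup_\theta W_\theta$.*

*(ii) Let $f^1_t$ and $f^2_t$ be $C^2$ curves in $\mathbb V^r$ that cross the same $W_\theta$ transversally at $t=0$. Then there is a $C^{1+\beta}$ diffeomorphism $\eta$ between neighbourhoods of $0$ such that, for every $\theta'\in\Theta^{\mathbb N}$, we have $f^1_t\in W_{\theta'}$ if and only if $f^2_{\eta(t)}\in W_{\theta'}$.*

Theorem 1 is proved in Section 2.6. Part (ii) is the universality of parameter space for $C^2$ maps. Its counterpart in phase space is due to de Melo and Pinto [7].

For the next statement we recall the work of Sullivan [10], McMullen [6] and Lyubich [5], in the form given in [4]. There are a Banach space $\mathbb A$ of even analytic functions and a compact set $\mathbb K\subset1+\mathbb A$ on which $R$ is conjugate to the shift on $\Theta^{\mathbb Z}$. This set is hyperbolic for an iterate $R^{n_0}$, and its local unstable manifolds $W^u(g)$ are analytic curves. The operator $R$ is not differentiable on $\mathbb U^r$, so there hyperbolicity is expressed through the behaviour of orbits.

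**Theorem 2.** *Let $2<r<3$. There are $\beta>0$, an iterate $T=R^m$, and neighbourhoods $\mathcal B(g)\subset\mathbb U^r$ of uniform size of the maps $g\in\mathbb K$, with the following properties.*

*(i) The set $W(g)=\{f:T^nf\in\mathcal B(T^ng)\text{ for all }n\ge0\}$ is a $C^{1+\beta}$ graph of codimension one. On it, $\|T^nf-T^ng\|_{C^r}\le C4^{-n}\|f-g\|_{C^r}$.*

*(ii) If $T^jf\in\mathcal B(T^jg)$ for $0\le j\le n$, then the $C^r$ distances from $f$ to $W(g)$ and from $T^nf$ to $W^u(T^ng)$ are at most $C2^{-n}$.*

*(iii) The graphs $W(g)$ and their tangent hyperplanes vary continuously with $g$. Their holonomy between transversal $C^2$ curves extends locally to a $C^{1+\beta}$ diffeomorphism.*

Theorem 2 is proved in Section 2.7. The range $r\ge3$ is covered by de Faria, de Melo and Pinto [4]. For $r=2$ hyperbolicity fails already for period doubling, by Chandramouli, Martens, de Melo and Tresser [1]. Davie [2] reached every $r>2$ for the local stable manifold of period doubling, by estimates that use the concavity of that fixed point. Table 1 compares our results with the best ones known to us for bounded type.

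| Statement | In [4], with $\alpha$ close to $1$ | Here |
|---|---|---|
| Hyperbolic picture in $\mathbb U^r$ | $r\ge2+\alpha$ | $r>2$ |
| Global stable sets in $\mathbb V^r$ | $r\ge3+\alpha$; immersed, $C^1$ | $r\ge2$; embedded, $C^{1+\beta}$ |

Table 1.

### 1.1. The unstable expansion and the period

Let $p_n(f)$ be the product of the first $n$ renormalization periods of $f$. For $g\in\mathbb K$ and $n$ a multiple of $n_0$, let $\delta_n(g)$ be the factor by which $DR^n(g)$ multiplies the unstable direction.

**Theorem 3.** *There are $\rho>1$ and $C$ such that $|\delta_n(g)|\ge C^{-1}\rho^np_n(g)$ for all $g\in\mathbb K$ and all multiples $n$ of $n_0$.*

Differentiating $R^n$ at a $C^2$ map costs one derivative. On functions with only one derivative, the linearized operator can amplify fine oscillations by the factor $p_n$. Theorem 3 says that the unstable direction still dominates these oscillations.

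We prove Theorem 3 in Section 3.3. The proof uses two sign theorems from Smania's recent preprint [9], which we state in Section 3.1. For period doubling, bounds on the unstable eigenvalue go back to Eckmann and Epstein [3].

### 1.2. Constants

The constants $C$, $\kappa\in(0,1)$ and $\beta\in(0,1)$ do not depend on $g\in\mathbb K$ or on the running number of renormalizations. Constants denoted by $K$ may depend on an iterate or a map that has been fixed. All of them may change from line to line. The supremum norm is $\|\cdot\|_0$.

For $0<a\le1$ and $k\le\infty$, a choice of $j$ proportional to $\log(1/a)$, or $j=k$ if that is smaller, gives
$$\inf_{0\le j\le k}(\kappa^j+K^ja)\le K'(\kappa^k+a^\beta),\tag{1}$$
where $K'$ and $\beta$ depend only on $\kappa$ and $K$.

## 2. The stable lamination

Here we deduce Theorems 1 and 2 from Theorem 3. Lemmas 1 to 4 do not use Theorem 3, and they will also serve in its proof.

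### 2.1. The limit set

We begin with the known results that we need. Put $\lambda_n=f^{p_n}(0)$ and $\Delta_{j,n}=f^j([-|\lambda_n|,|\lambda_n|])$. The intervals $\Delta_{j,n}$ with $0\le j<p_n$ are disjoint, and form *level* $n$. All maps close enough to an infinitely renormalizable map share its first $n$ permutations.

**(K1) Hyperbolicity** [4, Theorems 2.1, 2.3 and 2.4]. The operator $R^{n_0}$ is analytic near $\mathbb K$ in $1+\mathbb A$. There are unit vectors $e_g\in\mathbb A$, tangent to $W^u(g)$, and functionals $\ell_g$ with $\ell_g(e_g)=1$, both continuous in $g$. For multiples $n$ of $n_0$, we have $DR^n(g)e_g=\delta_n(g)e_{R^ng}$, $|\delta_n(g)|\ge C^{-1}\kappa^{-n}$ and
$$\|DR^n(g)v-\delta_n(g)\ell_g(v)e_{R^ng}\|_{\mathbb A}\le C\kappa^n\|v\|_{\mathbb A}.$$
The space $\mathbb A$ contains all even polynomials that vanish at $0$.

**(K2) Real bounds** [10], [8, Chapter VI]. Let $f$ belong to $\mathbb K$, or be a quadratic polynomial with type in $\Theta^{\mathbb N}$. Each interval of level $n+1$ has at least $C^{-1}$ times the length of the interval of level $n$ containing it. The total length of level $n$ is at most $C\kappa^n$. For $1\le i\le j\le p_n$, the diffeomorphism $f^{j-i}:\Delta_{i,n}\to\Delta_{j,n}$ has distortion at most $C$.

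**(K3) Convergence** [7, Lemma 2, Theorem 3 and the proof of Theorem 1]. If $f\in\mathbb V^2$ and $g\in\mathbb K$ have the same type, then $R^nf-1$ is bounded in $\mathbb B^2$ and $\|R^nf-R^ng\|_0\to0$. Both statements are uniform in $g$ and locally uniform in $f$.

### 2.2. The derivative of renormalization

In this section we estimate the linearization of $R^n$ in a weak norm and in a strong norm. The scheme follows Davie [2] and [4].

Fix $n$, and write $p=p_n$, $\lambda=\lambda_n$, $\Delta_j=\Delta_{j,n}$ and $F=R^nf$. Put
$$x_j=f^j(\lambda x),\qquad a_j=\lambda^{-1}(f^{p-1-j})'(x_{j+1}).$$
The pointwise derivative of $R^n(f+tv)$ at $t=0$ is
$$L_f^nv=Mv+Mv(0)\,(xF'-F),\qquad Mv=\sum_{j=0}^{p-1}a_j\,v(x_j).\tag{2}$$
These operators act on continuous functions and obey the chain rule. Let $X=x^2$. For $f\in\mathbb K$, (K2) gives
$$|a_j|\le\frac{C}{|\Delta_{j+1}|},\qquad\Big|\frac{dx_j}{dx}\Big|\le C|\Delta_j|,\qquad\Big|\frac{d(x_j^2)}{dX}\Big|\le C|\Delta_{j+1}|.\tag{3}$$

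The weak space $H$ consists of the functions $v=\varphi(x^2)$ with $\varphi$ Lipschitz and $\varphi(0)=0$. The norm $\|v\|_H$ is the Lipschitz constant of $\varphi$.

**Lemma 1.** *(i) For $f,\tilde f$ in a small $C^2$ ball around an infinitely renormalizable map,*
$$\|L^n_fv\|_0\le K\|v\|_0,\quad\|L^n_fv\|_H\le K\|v\|_H,\quad\|(L^n_f-L^n_{\tilde f})v\|_0\le K\|f-\tilde f\|_H\|v\|_H.$$
*(ii) For $g\in\mathbb K$, and for $f$ in a $C^2$ ball around $g$ whose radius depends only on $n$,*
$$\|L_g^nv\|_H\le Cp_n\|v\|_H+K\|v\|_0,\qquad\|(L^n_f-L^n_g)v\|_H\le Cp_n\|v\|_H.$$

**Proof.** We have $df/dX=f'(x)/2x$ and $d(xF'-F)/dX=F''(x)/2$. Hence $x_j^2$, $a_j$ and $xF'-F$ are $C^1$ functions of $X$, and as such they depend continuously on $f\in\mathbb U^2$. In the supremum norm they are Lipschitz functions of $f$ with respect to $\|f-\tilde f\|_{C^1}\le3\|f-\tilde f\|_H$. This proves (i).

By (3), each of the $p_n$ terms of $Mv$ has Lipschitz constant at most $C\|v\|_H+K\|v\|_0$ in $X$. This proves the first inequality in (ii). For the second, the same continuity gives
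$$(L_f^n-L^n_g)v=\sum_ja_j^g\,\big(v(x_j^f)-v(x_j^g)\big)+o(1)\|v\|_H$$
in the Lipschitz norm, as $f\to g$. Each bracket has supremum $o(1)\|v\|_H$ and Lipschitz constant at most $C|\Delta_{j+1}|\|v\|_H$. Now apply (3) again. ∎

For $f,\tilde f$ as in (i), let $\bar L=\int_0^1L^n_{f+t(\tilde f-f)}\,dt$, integrated pointwise. Then $R^n\tilde f-R^nf=\bar L(\tilde f-f)$. Therefore
$$\|R^n\tilde f-R^nf\|_H\le K\|\tilde f-f\|_H,\qquad\|R^n\tilde f-R^nf-L_f^n(\tilde f-f)\|_0\le K\|\tilde f-f\|_H^2.\tag{4}$$

The strong space $\mathcal Y$, with its norm $\|\cdot\|$ and an auxiliary norm $\|\cdot\|_-$, is one of the following.

- *Case A:* $\mathcal Y=\mathbb A^{2+\alpha}$ with $0<\alpha<1$, $\|v\|_-=\|v''\|_0$ and $\|v\|=\|v\|_-+[v'']_\alpha$, where $[\cdot]_\alpha$ is the Hölder constant.
- *Case B:* $\mathcal Y=\mathbb B^2$, with $\|v\|_-=\|\varphi'\|_0$ and $\|v\|=\|v\|_-+\|\varphi''\|_0$.

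In both cases $\|v\|_H\le\|v\|$.

**Lemma 2.** *For $g\in\mathbb K$, we have $\|L_g^nv\|\le C\kappa^n\|v\|+K\|v\|_-$. If $\|h-g\|_{\mathbb A}$ and $\|v\|$ are small enough, depending on $n$, then*
$$\|R^n(h+v)-R^nh-L_g^nv\|\le C\kappa^n\|v\|.$$

**Proof.** In Case A, put $\xi_j=x_j$. In Case B, regard all functions as functions of $X$, let primes denote derivatives in $X$, and put $\xi_j=x_j^2$ and $\alpha=0$. Differentiating $x_{j+1}=f(\xi_j)$ twice gives
$$F''=\sum_jb_j\,f''(\xi_j)+B,\qquad b_j=a_j(\xi_j')^2.\tag{5}$$
Here $B=0$ in Case A, and $B=\sum_{j\ge1}2a_jf'(\xi_j)(x_j')^2$ in Case B.

We claim that, at $f=g$,
$$\sum_j\|b_j\|_0\|\xi_j'\|_0^\alpha\le C\kappa^n.\tag{6}$$
In Case B, (3) bounds the terms by $C|\Delta_{j+1}|$. In Case A, we have $|\Delta_{j+1}|\ge C^{-1}|\Delta_j|\max_{\Delta_j}|x|$, so the terms are at most
$$C\frac{|\Delta_j|^{2+\alpha}}{|\Delta_{j+1}|}\le C\int_{\Delta_j}|x|^{\alpha-1}dx.$$
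Their sum is then at most $C(\sum_j|\Delta_j|)^\alpha$. In both cases (K2) proves the claim.

Now let $f=h+v$. Consider the expressions $G(h,v)$ obtained from the variable by sums, products, division by $\lambda$, and composition with $h,h',h'',v,v'$. Measure them in the $C^1$ norm in Case A, and in the $C^0$ norm in Case B. As $(h,v)\to(g,0)$, we have $G(h,0)\to G(g,0)$ and
$$G(h,v)=G(h,0)+\dot Gv+o(\|v\|),$$
where $\dot G$ is linear and $\dot Gv$ has norm at most $K\|v\|_-$.

This follows by induction on the expression, uniformly in $g$. The only steps that are not smooth are the compositions with $v$ and $v'$. There, replacing $G(h,v)$ by $G(g,0)$ costs $o(\|v\|)$, because $v''$ is Hölder in Case A and bounded in Case B.

The functions $\xi_j$, $b_j$, $F'$ and $G=\sum_jb_jh''(\xi_j)+B$ are such expressions. By (5),
$$(R^n(h+v)-R^nh)''=\sum_jb_j^f\,v''(\xi^f_j)+\dot Gv+o(\|v\|).$$
Take $h=g$, replace $v$ by $tv$, divide by $t$ and let $t\to0$. This gives
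$$(L_g^nv)''=\sum_jb_j^g\,v''(\xi_j^g)+\dot Gv.$$
Together with (6) and the expansion of $F'$, this proves the first inequality.

For the second, subtract the last two formulas. In Case B, both sums are at most $C\kappa^n\|v\|$ by (6). In Case A, the difference is $\sum_jb_j^g(v''(\xi^f_j)-v''(\xi^g_j))+o(\|v\|)$. Each bracket has supremum $o(\|v\|)$ and Hölder constant at most $3\|(\xi^g_j)'\|_0^\alpha\|v\|$, so (6) applies again. ∎

**Lemma 3.** *The convergence in (K3) holds in $\mathbb B^2$, with the same uniformity.*

**Proof.** Work in Case B. By (K3) and interpolation, $\|R^kf-R^kg\|_-\to0$. The functions $b_j$, $\xi_j$ and $B$ in (5) involve no second derivatives. So (5) and (6), for a large fixed $n$, give
$$\|R^{k+n}f-R^{k+n}g\|\le\tfrac12\|R^kf-R^kg\|+o(1)$$
as $k\to\infty$. The lemma follows by iteration. ∎

### 2.3. The invariant splitting

In this section we extend the splitting of (K1) to $H$ and to $\mathcal Y$, by a quasi-compactness argument (compare [4, Sections 4 and 5]).

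**Lemma 4.** *Let $\mathcal X$ be $H$ or $\mathcal Y$, and let $m$ be a multiple of $n_0$. There is a bounded operator $\Pi:\mathcal X\to\mathbb A$ such that, for all $g\in\mathbb K$, the norm of $L_g^m(1-\Pi)$ on $\mathcal X$ is at most $Cp_m(g)$ if $\mathcal X=H$, and at most $C\kappa^m$ if $\mathcal X=\mathcal Y$. If $g_i=R^{mi}g$, $u_0=v$ and $u_{i+1}=L^m_{g_i}(1-\Pi)u_i$, then*
$$L_g^{mn}v=u_n+\sum_{i<n}L_{g_i}^{m(n-i)}\Pi u_i.\tag{7}$$

**Proof.** Bernstein polynomials do not increase supremum norms or Hölder constants, and they converge uniformly on Hölder balls. Replace $\varphi$ in $H$, $v''$ in Case A, or $\varphi'$ in Case B by its Bernstein polynomial of high degree, and integrate as needed. This defines $\Pi$, and the bounds follow from Lemmas 1 and 2. Identity (7) holds by induction on $n$. ∎

**Lemma 5.** *The functionals $\ell_g$ extend to $H$, and $g\mapsto\ell_g\in H^*$ is continuous. For multiples $n$ of $n_0$, we have $\ell_{R^ng}L_g^n=\delta_n(g)\ell_g$ and*
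$$\|L_g^nv-\delta_n(g)\ell_g(v)e_{R^ng}\|_H\le C\kappa^n|\delta_n(g)|\,\|v\|_H,\tag{8}$$
$$\|L_g^nv-\delta_n(g)\ell_g(v)e_{R^ng}\|\le C\kappa^n\|v\|,\tag{9}$$
$$|\ell_g(v)|\le C\|v\|_0^\beta\|v\|_H^{1-\beta}.\tag{10}$$

**Proof.** Put $d_i=\delta_{mi}(g)$. Let $w_i=|d_i|$ if $\mathcal X=H$, and $w_i=1$ if $\mathcal X=\mathcal Y$. By Lemma 4 and Theorem 3, we can fix $m$ so that $|d_{i+1}|\ge|d_i|$ and $\|u_i\|_{\mathcal X}\le2^{-i}w_i\|v\|_{\mathcal X}$. Define
$$\tilde\ell_g(v)=\sum_{i\ge0}\ell_{g_i}(\Pi u_i)/d_i.$$
Applying (K1) to each term of (7), we obtain
$$L_g^{mn}v-d_n\tilde\ell_g(v)e_{g_n}=u_n+\sum_{i<n}O\big(\kappa^{n-i}\|u_i\|_{\mathcal X}\big)-d_ne_{g_n}\sum_{i\ge n}\frac{\ell_{g_i}(\Pi u_i)}{d_i}.$$
The right side has norm at most $C\kappa^nw_n\|v\|_{\mathcal X}$. This gives (8) and (9) for multiples of $m$, and hence for all multiples of $n_0$.

The number $\tilde\ell_g(v)$ is determined by the property $\|L_g^nv/\delta_n(g)-\tilde\ell_g(v)e_{R^ng}\|_0\to0$. So it is the same in both spaces, it extends $\ell_g$, and it is equivariant.

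By (8), $|\ell_g(v)|\le C(C^n\|v\|_0+\kappa^n\|v\|_H)$, and (1) gives (10). Finally, (10) shows that $\ell_g$ is a limit in $H^*$, uniform in $g$, of its compositions with Bernstein operators. These are continuous in $g$ by (K1). ∎

### 2.4. Local stable sets

In this section we construct the local stable sets in $1+\mathcal Y$ and prove that they are smooth.

Put $\pi_gv=v-\ell_g(v)e_g$ and
$$|v|_g=\max(|\ell_gv|,\|\pi_gv\|),\qquad|v|^H_g=\max(|\ell_gv|,\|\pi_gv\|_H).$$
These norms are uniformly equivalent to $\|\cdot\|$ and $\|\cdot\|_H$. We omit the base point when it is clear.

Choose a large multiple $m$ of $n_0$, and then a small $\epsilon>0$. Put $T=R^m$, $g_j=T^jg$, $\delta=\delta_m(g)$ and $d_j=\delta_{mj}(g)$. Let $\mathcal B(g)$ be the convex set $\{g+v:|v|_g\le\epsilon\}$, and define $W(g)$ as in Theorem 2.

We arrange that $|\delta|\ge3$ and that the following estimates hold. By Lemma 2 and (9),
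$$|T(h+v)-Th-\delta\,\ell(v)e_{Tg}|\le\tfrac14|v|\tag{11}$$
whenever $\|h-g\|_{\mathbb A}$ and $\|v\|$ are below a threshold independent of $\epsilon$. Next, let $\bar L$ be the averaged derivative of $T$ between two maps of $\mathcal B(g)$ at distance at most $a$ from $g$. Then
$$|\ell(\bar Lv)-\delta\,\ell(v)|\le Ka^\beta|v|^H,\qquad\|\pi\bar Lv\|_H\le|\delta|\,|v|^H.\tag{12}$$
The first inequality follows from (10) and Lemma 1. In the second, (8) and Lemma 1 give the factor $C\kappa^m|\delta|+Cp_m$, which is at most $|\delta|$ by Theorem 3.

We say that $f$ *follows $g$ up to time $n$* if $T^jf\in\mathcal B(g_j)$ for $0\le j\le n$. A vector $v$ is *vertical* if $|v|=|\ell(v)|$. By (11), if $v$ is vertical, then $T(h+v)-Th$ is vertical and at least twice as long. If $T(h+v)-Th$ is not vertical, then its length is at most $|v|/4$.

**Lemma 6.** *If $f$ follows $g$ up to time $n\le\infty$, then*
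$$|T^jf-g_j|\le\max(4^{-j}|f-g|,\,2^{j-n}\epsilon)\qquad(j\le n).$$
*For every $f\in\mathcal B(g)$, the line $f+\mathbb Re_g$ meets $W(g)$.*

**Proof.** If $T^jf-g_j$ is vertical, the difference at least doubles at each step until time $n$. Otherwise no earlier difference was vertical, and the length has been divided by at least four at each step. This proves the inequality.

The line meets $\mathcal B(g)$ in a segment which $\ell(\cdot-g)$ maps onto $[-\epsilon,\epsilon]$. Suppose that a compact subsegment follows $g$ up to time $n$, and that $\ell(T^n\cdot-g_n)$ maps it onto $[-\epsilon,\epsilon]$. The function $\ell(T^{n+1}\cdot-g_{n+1})$ is continuous on it by (4). By (11), its image covers $[-\epsilon,\epsilon]$, and the $\pi$-component has norm at most $\epsilon/4$. So a smaller segment has the same properties for $n+1$. The intersection of these segments lies in $W(g)$. ∎

**Lemma 7.** *For $f\in W(g)$, the limit*
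$$\Lambda_f(v)=\lim_{j\to\infty}\ell_{g_j}(L_f^{mj}v)/d_j$$
*exists in $H^*$. It is continuous in $(g,f)$ when $f$ is given the topology of $H$. It satisfies $\Lambda_f(e_g)\ge1/2$ and an inequality of the form (10).*

*If $\tilde f$ follows $g$ up to time $n\le\infty$ and $v_j=T^j\tilde f-T^jf$, then for $k\le n$,*
$$|\ell(v_k)/d_k-\ell(v_0)|\le\tfrac12|v_0|^H,\tag{13}$$
$$|\ell(v_k)/d_k-\Lambda_f(v_0)|\le K\big(\kappa^k+\kappa^{n-k}+\|v_0\|_H^\beta\big)\|v_0\|_H.\tag{14}$$

**Proof.** Let $\bar L_j$ be the averaged derivative of $T$ between $T^jf$ and $T^j\tilde f$. Take any $u_0\in H$, and put $u_{j+1}=\bar L_ju_j$. By Lemma 6 and (12), with $\epsilon_j=K\epsilon^\beta(\kappa^j+\kappa^{n-j})$,
$$\frac{|u_{j+1}|^H}{|d_{j+1}|}\le(1+\epsilon_j)\frac{|u_j|^H}{|d_j|},\qquad\Big|\frac{\ell(u_{j+1})}{d_{j+1}}-\frac{\ell(u_j)}{d_j}\Big|\le\epsilon_j\frac{|u_j|^H}{|d_j|}.$$
For small $\epsilon$ we have $\sum\epsilon_j\le1/4$. Hence, for $j\le k\le n$,
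$$\Big|\frac{\ell(u_k)}{d_k}-\frac{\ell(u_j)}{d_j}\Big|\le\min\big(\tfrac12,\,K(\kappa^j+\kappa^{n-k})\big)|u_0|^H.\tag{15}$$
This contains (13).

With $\tilde f=f$, (15) shows that the limit $\Lambda_f$ exists, with error at most $K\kappa^j$ at stage $j$, and that $\Lambda_f(e_g)\ge1/2$. Each stage is continuous in $(g,f)$ by Lemma 1(i) and Lemma 5, so $\Lambda_f$ is continuous too. Moreover,
$$|\Lambda_f(v)|\le K\kappa^j\|v\|_H+K^{j+1}\|v\|_0^\beta\|v\|_H^{1-\beta}$$
for every $j$, and (1) gives (10) for $\Lambda_f$.

Iterating (4), we find that $v_j-L_f^{mj}v_0$ has supremum at most $K^j\|v_0\|_H^2$ and $H$-norm at most $K^j\|v_0\|_H$. By (10), the value of $\ell$ on it is at most $K^j\|v_0\|_H^{1+\beta}$. Using (15) twice, we bound the left side of (14) by
$$K\big(\kappa^j+\kappa^{n-k}+K^j\|v_0\|_H^\beta\big)\|v_0\|_H$$
for every $j\le k$. Now apply (1). ∎

Call a map $P$ from a ball in a Banach space to $1+\mathcal Y$ *admissible* if it is continuous and there are linear maps $P'(z)$ with
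$$\|P(z+u)-P(z)\|_H\le K\|u\|,\qquad\|P(z+u)-P(z)-P'(z)u\|_0\le K\|u\|^2.$$
These conditions imply $\|P'(z)u\|_H\le K\|u\|$. Every $C^2$ curve is locally admissible.

**Lemma 8.** *For $f\in\mathcal B(g)$, there is a unique number $\chi_g(f)$ such that $\hat f=f-\chi_g(f)e_g\in W(g)$. Let $P$ be admissible, with $P(z_0)$ in the interior of $\mathcal B(g)$. Then, for $h\in\mathbb K$ near $g$, the function $\chi_h\circ P$ is $C^{1+\beta}$ near $z_0$. This function and its derivative are continuous in $(h,z)$.*

**Proof.** Existence was shown in Lemma 6. If $v_0$ is the difference of two points of $W(g)$, then $\ell(v_k)/d_k\to0$. So (13) gives $|\ell(v_0)|\le\frac12\|\pi v_0\|_H$, which proves uniqueness.

The projections of $f$ and $f+v$ to $W(g)$ differ by $v_0=v-(\chi_g(f+v)-\chi_g(f))e_g$. The last inequality gives $\|v_0\|_H\le C\|v\|_H$. Thus (14), with $n=\infty$ and $k\to\infty$, yields
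$$\Big|\chi_g(f+v)-\chi_g(f)-\frac{\Lambda_{\hat f}(v)}{\Lambda_{\hat f}(e_g)}\Big|\le K\|v\|_H^{1+\beta}.\tag{16}$$
By (16) and by (10) for $\Lambda$, the function $\chi_h\circ P$ has a first order expansion with a uniform remainder $K\|u\|^{1+\beta}$. It is therefore $C^{1+\beta}$, uniformly in $h$.

It remains to prove continuity in $h$. Let $h_k\to h$ and $\chi_{h_k}(f)\to t$. We show by induction on $j$ that $T^j(f-te_h)\in\mathcal B(T^jh)$. This is clear for $j=0$. At the next step, the bound on the $\ell$-component passes to the limit by (4), and the bound on the $\pi$-component follows from (11). Hence $t=\chi_h(f)$. The derivative is then continuous by (16) and Lemma 7. ∎

### 2.5. The holonomy

In this section we compare two curves that cross the same local stable set.

Let $f^1_t$ and $f^2_t$ be admissible curves, with $f_0^i\in W(g)$ interior to $\mathcal B(g)$. Suppose that $\frac{d}{dt}\chi_g(f_t^i)\ne0$ at $t=0$. By Lemma 8, for $h\in\mathbb K$ near $g$, each curve meets $W(h)$ at a unique small parameter $t_i(h)$, which is continuous in $h$.

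**Lemma 9.** *The correspondence $t_1(h)\mapsto t_2(h)$ is well defined. It extends to a $C^{1+\beta}$ diffeomorphism between neighbourhoods of $0$.*

**Proof.** Take $h,h'$ in a small compact neighbourhood of $g$ in $\mathbb K$. Put $t_i=t_i(h)$ and $t_i'=t_i(h')$. Let $\mu_i(h)$ be the value of $\Lambda_{f^i_{t_i}}$, formed along the orbit of $h$, on the velocity of the $i$-th curve at $t_i$. By Lemma 8, $\mu_i(h)$ is bounded away from $0$ and $\infty$.

Choose $\epsilon_1\le\epsilon/2$ so that the norms $|\cdot|$ at two points of $\mathbb K$ within distance $\epsilon_1$ differ by a factor of at most $2$. Put $u_j=T^jh'-T^jh$, and let $n$ be the first time with $|u_n|>\epsilon_1$. It is as large as we wish if the neighbourhood is small.

Both maps $f^i_{t_i'}$ follow $h$ up to time $n-1$. At time $0$ this holds because they are close to $f_0^i$. At later times it holds because they lie in $W(h')$, so that Lemma 6 applies. If $n=\infty$, we conclude that $t_i'=t_i$ for both $i$.

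Suppose that $n<\infty$. By (11), $|u_{j+1}|\le K|u_j|$ for $j<n$. So there is a small fixed $\zeta>0$ such that $k=n-\lceil\zeta n\rceil$ satisfies $|u_k|\ge2^{-k}$. Then $u_k$ is vertical, since otherwise $|u_k|\le4^{-k}\epsilon$. By Lemma 6,
$$\ell\big(T^kf^i_{t_i'}-T^kf^i_{t_i}\big)=\ell(u_k)+O(4^{-k})=\ell(u_k)\big(1+O(2^{-k})\big).$$
Apply (14) along the orbit of $h$, and use admissibility. We get
$$\frac{\ell(u_k)}{\delta_{mk}(h)}=(t_i'-t_i)\Big(\mu_i(h)+O\big(\kappa^n+|t_i'-t_i|^\beta\big)\Big),\qquad i=1,2.$$
The left side has modulus at least $K^{-n}$. Hence the two differences $t_i'-t_i$ are nonzero and comparable, and $\kappa^n$ is bounded by a fixed positive power of each. With $D(h)=\mu_1(h)/\mu_2(h)$, we obtain
$$|t_2'-t_2-D(h)(t_1'-t_1)|\le K|t_1'-t_1|^{1+\beta}.$$
Exchanging $h$ and $h'$ gives $|D(h)-D(h')|\le K|t_1'-t_1|^\beta$.

Choose one $h$ for each value of $t_1$. The last two inequalities are then the hypotheses of Whitney's extension theorem. The $C^{1+\beta}$ extension has nonzero derivative at $0$. ∎

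### 2.6. Proof of Theorem 1

We work in Case B. Let $f_0\in W_\theta$. Fix a past in the shift, and let $g_{\theta'}\in\mathbb K$ be the map with this past and with type $\theta'$.

By Lemma 3, there is $n$ such that every $f$ near $f_0$, of any type $\theta'\in\Theta^{\mathbb N}$, satisfies
$$|T^jf-T^jg_{\theta'}|\le\epsilon/2\qquad(j\ge n).$$
The map $T^n$ is continuous near $f_0$ in $\mathbb V^2$. By (4), it is admissible on a small ball $\mathcal O\subset\mathbb V^r$ around $f_0$. We may assume that all types occurring in $\mathcal O$ are close to $\theta$. For $\theta'$ close to $\theta$, put
$$\Psi_{\theta'}=\chi_{T^ng_{\theta'}}\circ T^n:\mathcal O\to\mathbb R.$$
By the choice of $n$, this function vanishes on $W_{\theta'}\cap\mathcal O$. Conversely, every map in $W(g)$ has the type of $g$. Hence $W_{\theta'}\cap\mathcal O=\Psi_{\theta'}^{-1}(0)$. By Lemma 8, $\Psi_{\theta'}$ is $C^{1+\beta}$, and its derivative is continuous in $(\theta',f)$.

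Let us check that $D\Psi_\theta(f_0)\ne0$. By (16), this functional is a nonzero multiple of $\Lambda_{T^nf_0}\circ L^{mn}_{f_0}$. Use the notation of (2) for the iterate $R^{mn}$, and let $e=e_{T^ng_\theta}$.

The intervals $\pm\Delta_j$, $0<j<p$, are disjoint from $\Delta_0$, and $a_0$ does not vanish. So there is $u\in H$ that vanishes on these intervals and satisfies $u(\lambda x)=e(x)/a_0(x)$. Then $Mu=e$ and $Mu(0)=0$, whence $L_{f_0}^{mn}u=e$. By Lemma 7, our functional is nonzero on $u$. By (10) for $\Lambda$, it is also nonzero on a Bernstein polynomial of $u$ in $X$, which belongs to $\mathbb B^r$.

The implicit function theorem now gives (i). Lemma 9, applied to the admissible curves $T^nf^i_t$, gives (ii). ∎

### 2.7. Proof of Theorem 2

We work in Case A. Parts (i) and (iii) follow from Lemmas 6, 8 and 9.

Let $f$ follow $g$ up to time $n$. Inequality (13), applied to $f$ and $\hat f$, gives $|\chi_g(f)|\le4\epsilon/|d_n|$. This is the first bound in (ii).

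For the second, choose $h_n\in W^u(g_n)$ with $\ell(T^nf-h_n)=0$. Its backward orbit $h_j\in W^u(g_j)$ satisfies $\|h_j-g_j\|_{\mathbb A}\le K\epsilon$. So (11) applies to the differences $v_j=T^jf-h_j$. Since $\ell(v_n)=0$, no nonzero $v_j$ is vertical. Hence $|v_n|\le4^{-n}|v_0|$. ∎

## 3. Expansion and period

We first bound from below the speed of renormalization along the family $f_c(x)=x^2+c$. We then transfer the bound to $\mathbb K$.

### 3.1. First return sums

In this section we express the derivative of a first return sum as a sum of nonnegative terms.

Let $f_c$ be infinitely renormalizable. Then $-2<c<-1$, all cycles are repelling, and the preimages of the critical point are dense in $[c,-c]$ (see [8]). The map $Q(z)=(z+c)^2$ preserves $[0,c^2]$. It is conjugate to $f_c$ by $z\mapsto z+c$, and it also satisfies $Q(x^2)=f_c(x)^2$. Put
$$S_d(s)=\sum_{j=0}^{d-1}\frac1{(Q^j)'(s)}.$$
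We call $(s,d)$ a *first return* if $0<s\le c^2$, $Q^d(s)\le s$, and $Q^i(s)>s$ for $0<i<d$. We use two results of Smania, valid when all cycles are repelling.

**(S1)** [9, Theorem 5.2, as stated in §1.5]. Let $m\ge1$, $0\le x\le y$, $y>0$, $Q^m(x)=y$, and $Q^i(x)>y$ for $0<i<m$. Then the local inverse $G$ of $Q^m$ with $G(y)=x$ satisfies $G''(y)/G'(y)<0$.

**(S2)** [9, Theorem 1.4 and formula (1.8)]. If $(s,d)$ is a first return with $s<c^2$ and $Q^d(s)=0$, then $S_d(s)>0$.

Let $(s,d)$ be a first return, and put $z_i=Q^i(s)$. The points $z_1,\dots,z_{d-1}$ are distinct, since otherwise the orbit would never return. For $0<k<d$, let $k^-<k<k^+$ be the nearest indices on each side at which $z_i<z_k$. Put $N_k=-G''(z_k)/G'(z_k)$, where $G$ is the local inverse of $Q^{k-k^-}$ sending $z_k$ to $z_{k^-}$. By (S1), $N_k>0$.

The grouping by minima in the next lemma is also due to Smania, who proves a quantitative form of its second assertion [9, Theorem 5.1]. We derive the form we need from (S1) and (S2).

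**Lemma 10.** *For every first return $(s,d)$,*
$$-S_d'(s)=\sum_{k=1}^{d-1}N_k\,S_{k^+-k}(z_k)\qquad\text{and}\qquad S_d(s)\ge0.\tag{17}$$

**Proof.** Since $Q''/(Q')^2=1/(2Q)$, differentiation gives
$$-S_d'(s)=\sum_{1\le i\le j<d}\frac1{2z_i\,(Q^{j-i})'(z_i)},\qquad N_k=\sum_{k^-<i\le k}\frac1{2z_i\,(Q^{k-i})'(z_i)}.$$
The least of $z_i,\dots,z_j$ is $z_k$ exactly when $k^-<i\le k\le j<k^+$. Grouping the terms according to $k$ proves the identity.

We prove the inequality by induction on $d$, starting from $S_1=1$. Let $d\ge2$. Let $s^*$ be the supremum of the numbers $t$ such that $(u,d)$ is a first return for all $u\in[s,t]$. By the identity and the induction hypothesis, $S_d(s)\ge S_d(s^*)$.

At $s^*$, one of the inequalities between $Q^i(u)$ and $u$, $1\le i\le d$, becomes an equality. Thus $s^*$ is the least point of a cycle. Its period $e$ divides $d$, because $Q^d(s^*)\le s^*$. If $\mu$ is its multiplier, then
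$$S_d(s^*)=S_e(s^*)\,\big(1+\mu^{-1}+\dots+\mu^{1-d/e}\big).$$
The last factor is positive because $|\mu|>1$. If $e<d$, we are done by induction.

Suppose that $e=d$. By maximality of $s^*$, we have $Q^d(u)>u$ for some $u>s^*$ arbitrarily close to $s^*$. So $\mu>1$. Choose a small interval $J=(s^*,s^*+\varepsilon)$ on which $(Q^d)'\ge\mu_1>1$, and such that $Q^i(J)$ lies to the right of $J$ for $0<i<d$.

We claim that some $u\in J$ stays above $s^*$ until it lands on $0$. Take a preimage $y\in J$ of $0$ very close to $s^*$, and let $n>d$ be the first time with $Q^n(y)<s^*$. Let $U$ be the component of $\{Q^n<s^*\}$ containing $y$.

No point of $U$ visits $s^*$ before time $n$, so $Q^i(U)\subset(s^*,\infty)$ for $0\le i<n$. In particular $Q^d(y)\notin U$, and so $U\subset(s^*,Q^d(y))\subset J$. By Rolle's theorem, $Q^n$ has a critical point $u\in U$. Then $Q^i(u)=0$ for some $i\le n$, and necessarily $i=n$. This proves the claim.

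Let $u_l\in J$ be the successive preimages of $u$ under $Q^d|J$. They decrease to $s^*$. For large $l$, the pair $(u_l,dl+n)$ satisfies the hypotheses of (S2). Hence
$$0<S_{dl+n}(u_l)=\sum_{i<l}\frac{S_d(u_{l-i})}{(Q^{di})'(u_l)}+\frac{S_n(u)}{(Q^{dl})'(u_l)}.$$
By dominated convergence, the right side tends to $S_d(s^*)/(1-\mu^{-1})$. So $S_d(s^*)\ge0$. ∎

### 3.2. Growth along the quadratic family

In this section we show that every level of renormalization makes a definite contribution to (17).

Let $f_c$ have type in $\Theta^{\mathbb N}$. We use $\lambda_k=f_c^{p_k}(0)$ and $\Delta_{j,k}$ for the map $f_c$ itself, with $p_0=1$. The intervals
$$Z_{j,k}=\{x^2:x\in\Delta_{j,k}\}=\Delta_{j+1,k}-c,\qquad0\le j<p_k,$$
are disjoint, and $Q$ maps each into the next, cyclically. The leftmost one is $Z_{0,k}=[0,\lambda_k^2]$. Put
$$J_k=Z_{p_k,\,k+1},\qquad J_k'=Z_{p_k+p_{k+1},\,k+2}\subset J_k.$$
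The interval $J_k$ contains $Q^{p_k}(0)=\lambda_k^2$, so it is the rightmost interval of level $k+1$ in $Z_{0,k}$. It follows that $(y,p_k)$ is a first return for every $y\in J_k$. The interval $Z_{p_k,k+2}$ also contains $\lambda_k^2$, and it is disjoint from $J_k'$. So (K2) gives
$$\lambda_k^2-y\ge C^{-1}\lambda_k^2\qquad(y\in J_k').\tag{18}$$

**Lemma 11.** *There is $\rho>1$, depending only on $\Theta$, such that $S_{p_n}(y)\ge C^{-1}\rho^np_n\lambda_n^2$ for $n\ge2$ and $y\in J_n'$.*

**Proof.** Let $\Gamma_k=p_k^{-1}\min_{J_k}(-S'_{p_k})$. By Lemma 10, $\Gamma_k\ge0$ and $S_{p_k}(\lambda_k^2)\ge0$. Integrating from $y$ to $\lambda_k^2$ and using (18), we get
$$S_{p_k}(y)\ge C^{-1}p_k\Gamma_k\lambda_k^2\qquad(y\in J_k').\tag{19}$$

Let $G:J_k\to Z_{0,k+1}$ be the inverse of $Q^{p_k}$, and put $N=-G''/G'$. By (S1), $N(\lambda_k^2)>0$. The map $G$ is a composition of the maps $z\mapsto-c\pm\sqrt z$, whose Schwarzian derivative is $3/(8z^2)$. Hence the Schwarzian derivative $\mathcal SG$ satisfies
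$$-N'(y)=\mathcal SG(y)+\tfrac12N(y)^2\ge\frac3{8y^2}.$$
By (18), $N\ge C^{-1}\lambda_k^{-2}$ on $J_k'$. Together with (19), this gives
$$N(y)S_{p_k}(y)\ge C^{-1}p_k\Gamma_k\qquad(y\in J_k').\tag{20}$$
For $k=0$, the left side equals $1/(2y)$, which is at least $1/8$.

Now apply (17) to $(s,p_n)$ with $s\in J_n$. For each $k\le n-2$, there are $p_n/p_{k+2}$ indices $0<i<p_n$ with $i\equiv p_k+p_{k+1}\pmod{p_{k+2}}$. For these indices, $z_i\in J_k'$ and $i^\pm=i\pm p_k$. So the $i$-th term of (17) is the left side of (20) at $y=z_i$.

These indices are divisible by $p_k$ and not by $p_{k+1}$, so different values of $k$ give different indices. All remaining terms of (17) are nonnegative. Since $p_{k+2}/p_k$ is bounded, there is $b=b(\Theta)>0$ with
$$\Gamma_n\ge b\Big(1+\sum_{k=1}^{n-2}\Gamma_k\Big).$$
The sums $\Sigma_n=1+\sum_{k=1}^n\Gamma_k$ therefore satisfy $\Sigma_n\ge(1+b)\Sigma_{n-2}$. Hence $\Gamma_n\ge C^{-1}\rho^n$ with $\rho=\sqrt{1+b}$. Now apply (19). ∎

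The map $f_c$ is linearly conjugate to $F_0(x)=1+cx^2$. Put $F_n=R^nF_0$ and $v_n=\partial_cF_n=L^n_{F_0}(x^2)$.

**Lemma 12.** *We have $\sum_{k\le n}\|v_k\|_0\ge C^{-1}\rho^np_n$.*

**Proof.** Let $M_n(x)=\lambda_n^{-1}(\partial_cf_c^{p_n})(\lambda_nx)$. By the chain rule,
$$\partial_cf_c^{p_n}(x)=(f_c^{p_n-1})'(f_c(x))\;S_{p_n}(x^2).$$
For $x\in\Delta_{0,n}$, the modulus of the first factor is comparable to $1/|\lambda_n|$, by (K2). So Lemma 11 gives $\|M_n\|_0\ge C^{-1}\rho^np_n$.

As in (2), we have $v_n=M_n+M_n(0)(xF_n'-F_n)$, where $M_n(0)=\partial_c\log|\lambda_n|$. The maps $F_k$ are bounded in $C^1$. The ratio $\lambda_{k+1}/\lambda_k$ is bounded away from zero, and it is the image of $0$ under a bounded iterate of $F_k$. Hence $|M_{k+1}(0)-M_k(0)|\le C\|v_k\|_0$. It follows that $\|M_n\|_0\le C\sum_{k\le n}\|v_k\|_0$. ∎

### 3.3. Proof of Theorem 3

Suppose first that $R^qg=g$, where $q$ is a multiple of $n_0$. Choose $\omega'>\omega>1$ with
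$$\omega^q>\max\big(p_q(g),|\delta_q(g)|\big).$$
Apply Lemma 4 in $H$, with a multiple $m$ of $q$ so large that $Cp_m\le\omega^m/2$. Then $\|u_i\|_H\le2^{-i}\omega^{mi}\|v\|_H$. By (7) and (K1), the norm of $L_g^n$ on $H$ is at most $K\omega^n$ for all multiples $n$ of $m$. Fix such an $n$ with $K\omega^n+Cp_n\le(\omega')^n$, where $C$ is the constant of Lemma 1(ii).

The real quadratic family contains a map $f_c$ with the type of $g$ (see [8]). By Lemma 3, $F_{jn}\to g$ in $C^2$ as $j\to\infty$. By Lemma 1(ii), the norm of $L^n_{F_{jn}}$ on $H$ is at most $(\omega')^n$ for large $j$. Hence $\|v_k\|_0\le K(\omega')^k$ for all $k$.

Comparing with Lemma 12, we get $(\omega')^q\ge\rho^qp_q(g)$. Letting $\omega$ and $\omega'$ decrease gives $\max(p_q(g),|\delta_q(g)|)\ge\rho^qp_q(g)$. Since $\rho>1$, this means that
$$|\delta_q(g)|\ge\rho^qp_q(g).$$

Now let $g\in\mathbb K$ be arbitrary, and let $n$ be a multiple of $n_0$. Let $g'\in\mathbb K$ be the fixed point of $R^n$ that has the same first $n$ permutations as $g$. Then $p_n(g')=p_n(g)$. The function $\log|\delta_n|$ is a Birkhoff sum of the continuous function $\log|\delta_{n_0}|$ over the shift. Hence $\log|\delta_n(g)|-\log|\delta_n(g')|=o(n)$, uniformly in $g$. The theorem follows after a slight decrease of $\rho$. ∎
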